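# Differential symbols and the rationality problem for moduli of $G$-bundles on a curve

Claude

*Autonomous unpublished manuscript*

**Introduction**

Let $G$ be a simple complex group of any isogeny type, and $X$ a smooth projective curve of genus $g\ge 2$. Write $\mathcal M_G$ for the stack of topologically trivial $G$-bundles on $X$, and $M_G$ for the moduli space of the semistable ones. Both are unirational. Their line bundles were studied in [L-S] and [B-L-S] and, for $G=\mathbf{SL}_r/\mu_s$, in [La].

Their birational type is much less understood. Rationality is known for vector bundles with fixed determinant of degree prime to the rank [K-S], and in some related cases ([Ho], [B-H]). The usual obstruction gives nothing, since the unramified Brauer group vanishes for $\mathbf{SL}_r$ and $\mathbf{PGL}_r$ [B-H-H].

Call a stack *stably rational* (resp. *retract rational*) if some vector bundle over a dense open substack is birational to a rational (resp. retract rational) variety. We prove the following (theorem 7.1).

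*Suppose that $G$ is not a half-spin quotient of $\mathbf{Spin}_{12},\mathbf{Spin}_{20},\mathbf{Spin}_{28},\dots$, and that $X$ is very general of large genus. Then $\mathcal M_G$ is stably rational if and only if $G$ is $\mathbf{SL}_r$ or $\mathbf{Sp}_{2r}$. If $G$ is exceptional or not simply connected, $M_G$ is not stably rational.*

Thus the answer is governed by the notion of special group. The theorem applies in particular to all the groups $\mathbf{SL}_r/\mu_s$ with $s>1$.

The proof attaches to a bundle a class in Milnor $K$-theory and reduces its differential symbol [B-K] modulo $p$. On a suitable curve, this produces functions whose $q$-th powers, for a large $q$, have controlled poles. Along a rational curve in the moduli space these functions must then be constant.

The use of differential forms in characteristic $p$ goes back to Kollár [Ko]; see [F-L] for a recent application to $R$-equivalence. Rational curves are followed along Gauss valuations in [S-T-Z], as they are in section 6 below.

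**Notation**

Let $p$ be a prime and $\mathbf k$ an algebraic closure of $\mathbf Q_p$, with $v(p)=1$ and residue field $\mathbb F$. Put $\Lambda=\mathcal O_{\mathbf k}/p$. A bar, or the word *reduction*, refers to reduction modulo the maximal ideal. Fields of characteristic $0$ contain all roots of unity. We identify their Galois cohomology, and the graded Witt ring, with Milnor $K$-theory ([Vo], [O-V-V]).

A *Gauss field* is an unramified algebraic extension $E$ of some $\mathbf k(x_1,\dots,x_s)$ with its Gauss valuation. If $K$ is its residue field, we put
$$R=\mathcal O_E/p\simeq K\otimes_{\mathbb F}\Lambda,\qquad S=K^p\otimes_{\mathbb F}\Lambda .$$
The $dx_i$ span a lattice of *integral* forms in $\Omega_{E/\mathbf k}$, which contains every $\mathrm{dlog}\,u$.

The Cartier operator is denoted by $\mathsf C$. A form in characteristic $p$ is *periodic* if all its iterates under $\mathsf C$ are defined and one of them gives it back. Any $\mathbb F$-linear combination of logarithmic forms is periodic. Periodic forms have at most simple poles, since $\mathsf C$ divides logarithmic pole orders by $p$.

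## 1. Invariants of torsors

**1.1.** From now on $G$ is neither $\mathbf{SL}_r$, nor $\mathbf{Sp}_{2r}$, nor an excluded half-spin group.

We view $H=\mu_p^l$ as an $\mathbf F_p$-vector space with dual $H^\vee$. An $H$-torsor over a field is given by $y=(y_1,\dots,y_l)$. Each $\chi\in H^\vee$ gives a monomial $y^\chi$, and each $\epsilon\in\bigwedge^nH^\vee$ gives a class $\epsilon(y)\in K_n/p$.

We attach to $G$ the following objects:

- a prime $p$ and an invariant $e$ of $G$-torsors with values in $K_n/p^t$, where $n=2$ or $3$;
- an isogeny $G'\to G$ and a finite abelian subgroup $\hat H\subset G'$ mapping onto a group $H=\mu_p^l$;
- an element $e_H\in\bigwedge^nH^\vee$ and independent elements $\xi_j\in H$, $j\in J$.

They will have two properties.

(a) The map $\xi\mapsto i_\xi e_H$ is injective. The $G$-torsor induced by an $\hat H$-torsor with image $y$ has invariant $p^{t-1}e_H(y)$.

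(b) Each $i_{\xi_j}e_H$ generates $\bigwedge^{n-1}\Pi_j$ for a subspace $\Pi_j\subset H^\vee$ of dimension $n-1$, and $\sum\Pi_j=H^\vee$. For $0\ne\chi\in\Pi_j$ there is a cocharacter $\lambda$ of $G'$ which commutes with $\ker(\chi|_{\hat H})$ and whose restriction to $\mu_p$ lifts $\xi_j$ to $\hat H$.

The values of $e$ will also satisfy a *size condition*. Recall that invariants of torsors over a discrete valuation ring are unramified and commute with specialization [G-M-S].

**1.2. Case S: $G$ is exceptional, or is $\mathbf{Spin}_r$ with $7\le r\le10$.** Take $p=3$ for $E_7$, $p=5$ for $E_8$, and $p=2$ otherwise. Put $n=3$ and $t=1$, and let $G'$ be the universal covering.

Let $e$ be the $p$-part of the Rost invariant. In types $E_6$ and $E_7$ it extends to the adjoint group, because $p$ does not divide the order of the centre [G-G]. The size condition is: *$e$ becomes a symbol over an extension of degree prime to $p$*.

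Let $\hat H=H$ be the non-toral subgroup $\mu_p^3$ of $G_2$, $F_4$ or $E_8$ (for $p=2,3,5$ respectively), inside $G'$. On it, $e$ is a non-zero multiple of $\{y_1,y_2,y_3\}$. For this and for the size condition, see [G-M-S] and [Ga]. Any basis $(\xi_j)$ satisfies (b), since subgroups of rank $2$ of $H$ are toral.

**1.3. Case B: $G$ is classical and not simply connected.** We use a representation $G\to\mathbf{PGL}_r$. Let $p^t$ be the $p$-part of $r$, and $e$ the $p$-primary part of the Brauer class, so that $n=2$. The size condition is: *the index of $e$ divides $p^t$*.

Let $H=\mu_p^{2t}\subset\mathbf{PGL}_{p^t}\subset \mathbf{PGL}_r$ be the image of the Heisenberg group, $e_H$ the commutator pairing, and $\hat H$ the preimage of $H$ in $G'$. For $\xi\neq0$, let $\lambda$ act on the successive eigenspaces of a lift $\tilde\xi$ with weights $-\frac{p-1}2,\dots,\frac{p-1}2$. It commutes with $\xi^\perp$.

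We need $\hat H$ to be abelian and to map onto $H$, and we need $\lambda$ to lift to $G'$ for $\xi$ in a basis $(\xi_j)$. This holds for the following choices. In each of them $\pi_1(G')=\mu_p$, and it is generated by commutators of lifts of elements of $\hat H$.

- For $G=\mathbf{SL}_r/\mu_s$, take $p\mid s$ and $G'=\mathbf{SL}_r/\mu_p$.
- For $G=G'=\mathbf{PSp}_r$, take $p=2$, the extraspecial group of symplectic type, and elements with $\tilde\xi^2=-1$.
- For $G=\mathbf{SO}_m$ or $\mathbf{PSO}_m$, take $p=2$, $G'=\mathbf{SO}_m$ and a (half-)spin representation. Then $\hat H$ is the diagonal subgroup, and $\lambda$ rotates a coordinate plane.
- For a half-spin quotient of $\mathbf{Spin}_r$ with $8\mid r$, take the standard representation and the real extraspecial group. Squaring in $\mathbf{Spin}_r$ is a quadratic map from $H$ to the centre, invariant under $\Omega^+_{2t}(2)$. It therefore takes a single non-trivial value $z$, which lies over $-1$. Take $G'=\mathbf{Spin}_r/\langle z\rangle\simeq G$ and elements with $\tilde\xi^2=-1$.

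**1.4. Case W: $G=G'=\mathbf{Spin}_r$ with $r\ge 11$.** Here $p=2$, $n=3$ and $t=1$. A torsor gives a quadratic form $\varphi$ with $\varphi+r\langle1\rangle\in I^3$, and $e$ is its class modulo $I^4$. The size condition is: *$\varphi$ has dimension $r$*.

Embed $H$ in $\mathbf{SO}_r$ by a set $\Phi$ of $r$ distinct characters, as follows.

For $r=14$, take $\mu_2^3\times\mu_2^3\subset G_2\times G_2$, and let $(\xi_j)$ be a union of bases of the two factors.

For $r\ne14$, write $r=2k+1$ or $2k+2$ with $k\ge5$ odd, or else $r=2k+7$ or $2k+8$ with $k\ge3$ odd. In the first case $H^\vee$ is generated by $c,b_1,\dots,b_k$ with $\sum b_i=0$, and we put $\Psi=\{0\}$. In the second case we add generators $d_1,d_2,d_3$, and $\Psi$ is the set of their seven non-zero combinations. Put
$$\Phi=\{b_i,\ b_i+c\}_{i}\cup(c+\Psi),\quad\text{together with }0\text{ if }r\text{ is even}.$$

The Witt class of $\varphi+r\langle1\rangle$ is $\langle1,y^c\rangle\langle1,y^{b_1},\dots,y^{b_k}\rangle$, plus $y^c\langle\langle y^{d_1},y^{d_2},y^{d_3}\rangle\rangle$ in the second case. It lies in $I^3$. Hence the preimage $\hat H$ of $H$ is abelian, and
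$$e_H=c\wedge\sum_{i<j}b_i\wedge b_j\quad(+\,d_1\wedge d_2\wedge d_3).$$

Let the $\xi_j$ be the elements which, among the generators, are non-zero exactly on $b_1$ and one other $b_i$, or exactly on one $d_i$. They span $\ker c$.

In all cases $\xi_j$ acts by $-1$ on four coordinates. A non-zero $\chi\in\Pi_j$ splits these into two planes, and $\lambda$ rotates both. This gives (b).

Let $\mathcal C\subset\mathbf F_2^\Phi$ be the image of $H$, and $\mathbf 1=(1,\dots,1)$. Since $l=\lfloor (r-1)/2\rfloor$, counting dimensions gives
$$(\mathcal C+\langle\mathbf 1\rangle)^\perp=\mathcal C\ \ (r\text{ odd}),\qquad(\mathcal C+\langle\mathbf 1\rangle)^\perp=\mathcal C+\langle\mathbf 1\rangle\ \ (r\text{ even}).\tag{1.4.1}$$
Since $\sum b_i=0$ is the only relation, we also have, for $r\ne14$,
$$\textstyle\bigcap_i\,(b_i+\Phi+\langle c\rangle)=\langle c\rangle.\tag{1.4.2}$$

## 2. A nodal curve

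**2.1.** Fix a power $q$ of $p$, which will be chosen in lemma 6.1. Choose an odd integer $N>2q$ dividing some $p^j+1$, and let $C$ be the curve $y^2+y=x^N$. It has good reduction.

The forms $\omega_\nu=x^{\nu-1}dx/(2y+1)$, for $0<\nu<N/2$, are a basis of eigenforms for $\mu_N$. Call these classes $\nu\in\mathbf Z/N$ *holomorphic*. The orbit of $\nu$ under multiplication by $p$ contains $-\nu$. So $\mathsf C$ is nilpotent on regular forms, and $\bar C$ has $p$-rank $0$. Dividing $1$ repeatedly by $p$, we find a non-holomorphic $\nu_0$ such that $p\nu_0,p^2\nu_0,\dots,q\nu_0$ are holomorphic.

The space $H^1(C,\mu_p)\otimes\mathbb F$ contains each non-trivial character of $\mu_N$ once. Let $\tau_\nu:H^1(C,\mu_p)\to\mathbb F$ be the corresponding coordinates, normalized so that $\tau_{p\nu}=\tau_\nu^p$.

A class $\eta$ is represented by a function whose divisor is divisible by $p$. Thus $\mathrm{dlog}\,\eta$ is regular modulo $p$, and by equivariance
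$$\mathrm{dlog}\,\eta\equiv\sum_{0<\nu<N/2}\varpi_\nu\tau_\nu(\eta)\,\omega_\nu\pmod p\tag{2.1.1}$$
for some $\varpi_\nu\in\mathcal O_{\mathbf k}$.

We have $0<v(\varpi_\nu)<1$. The first inequality holds because the $p$-rank is $0$. For $p=2$, the classes $1-x/x_0$ with $x_0^N=-1/4$ give $v(\varpi_\nu)=2\nu/N$. For $p$ odd, (2.1.1) is the Hodge–Tate map of the $p$-torsion of the jacobian. Its linearization has cokernel killed by $p^{1/(p-1)}$ [Far], so $v(\varpi_\nu)\le1/(p-1)$.

**2.2.** Let $\mathcal I$ be the set of triples $\iota=(j,\chi,\pm)$ with $j\in J$ and $0\ne\chi\in\Pi_j$. For each $\iota$, choose a basis $\xi_{\iota,1},\dots,\xi_{\iota,l}$ of $H$ such that $\chi(\xi_{\iota,i})=0$ for $i>1$.

We build a curve $X_0$ over $\mathbf Z_p^{\rm nr}$ from $C_0=\mathbf P^1$ and copies $C_\iota$ of $C$. For each $(\iota,i)$, glue a pair of points of $C_\iota$ to a pair of points of $C_0$, and glue $C_\iota$ to itself along $g(C)$ further pairs of points. Give all these pairs the *weight* $\xi_{\iota,i}$. Each pair defines a cycle in the dual graph. Complete these cycles to a basis $(\gamma)$ of its homology.

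Let $\mathcal H$ be the group of collections of functions on the components of $X_{0,\mathbf k}$, modulo $p^t$-th powers, which are unramified outside the nodes and have opposite orders on the two branches at each node. It has a basis $(\eta_i)$ consisting of bases of the groups $H^1(C_\iota,\mu_{p^t})$ and of one element $f_\gamma$ for each $\gamma$.

The map dlog sends $\mathcal H$ to $H^0(X_0,\omega)\otimes\mathcal O_{\mathbf k}/p^t$. The $\omega_{\iota,\nu}$, together with lifts of the $\mathrm{dlog}\,f_\gamma$, form a basis $(\vartheta)$ of $H^0(X_0,\omega)\otimes\mathcal O_{\mathbf k}$.

Multiplying the $f_\gamma$ attached to the pairs according to their weights gives an $H$-torsor $f=(f_1,\dots,f_l)$ on the smooth locus of $X_0$.

**Lemma 2.3.** – *Suppose that the glueing points are general modulo $p$, and let $\chi\neq0$. If $\vartheta\in H^0(\bar X_0,\omega)$ and $\bar f^{-\chi}\vartheta$ is exact on every component, then $\vartheta$ is a multiple of $\mathrm{dlog}\,\bar f^\chi$.*

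*Proof*: the condition is open, so we may treat each $\chi$ separately, over any extension of $\mathbb F$. Write $f$ for $\bar f^\chi$.

*First step.* Let $Z$ be $\bar C$ or $\mathbf P^1$. Take pairs of points $(P_i,Q_i)$ for $0\le i\le s$, where $s\ge g(Z)$, and integers $0<\alpha_i<p$. Put
$$D=\sum\big(\alpha_iP_i+(p-\alpha_i)Q_i\big).$$
Let $L$ be a line bundle whose Frobenius pull-back has a section $\sigma$ with divisor $D$. Consider the forms with poles bounded by $\sum_{i\ge1}(P_i+Q_i)$ whose residues add up to zero on each pair. The map $\vartheta\mapsto\mathsf C(\sigma\vartheta)$ sends them to $H^0(\Omega\otimes L)$. Both spaces have dimension $g(Z)+s$. I claim that the determinant $\Delta$ is non-zero for general points.

The scheme of all $(P_i,Q_i,L)$ is the fibre product of $Z^{2s+2}\to\operatorname{Pic}Z$ with the Verschiebung $\mathsf V$. It is finite, flat and radicial over $Z^{2s+2}$, and it is generically smooth because $s\ge g(Z)$. It is therefore integral. So it suffices to find a subscheme on which $\Delta$ is non-zero.

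On the subscheme where $Q_i=P_i$ for all $i\ge1$, the map is block triangular. One block is the map for $s=0$, defined by a section $\sigma_0$. The others are the values of $\mathrm{dlog}\,\sigma_0$ at the $P_i$, and these are generically invertible.

By flatness, it remains to treat the case $s=0$ on a fibre with $P_0=Q_0$, which is the scheme $\ker\mathsf V$. There the map computes the cohomology of the sheaf of locally exact forms, twisted by $L(-P_0)$. So $\Delta$ is an equation of Raynaud's theta divisor [Ra]. This divisor does not contain the scheme $\ker\mathsf V$ (the Dirac property, [To]). The claim follows.

Now allow poles at $P_0$ and $Q_0$ as well. Subtracting a multiple of $\mathrm{dlog}\,\sigma$, we see that the multiples of $\mathrm{dlog}\,\sigma$ are the only solutions. Additional pairs with $\alpha_i=0$ change nothing, since exactness forces the residues there to vanish.

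*Second step.* Work over an algebraically closed valued extension of $\mathbb F$. On $C_\iota$, choose one pair glued to $C_0$ whose weight is not killed by $\chi$. Put this pair and the self-glued pairs in general position modulo the maximal ideal. Give the two points of each remaining pair the same reduction.

Let $\vartheta\ne0$ be a solution on $C_\iota$. I claim that, over the pairs glued to $C_0$,
$$\max|\mathrm{res}_P\,\vartheta+\mathrm{res}_Q\,\vartheta|<\max|\mathrm{res}\,\vartheta|.$$
Scale $\vartheta$ so that it is primitive. The sums are then integral, so the claim is clear if some residue is not integral. Otherwise the reduction of $\vartheta$ has simple poles, and by exactness it has no pole where two points collide. By the first step it is a non-zero multiple of the reduction of $\mathrm{dlog}\,f$, and the claim follows again.

Finally take a solution on the whole curve. Subtract a multiple of $\mathrm{dlog}\,f$ so as to kill the residue at one point of $C_0$ where $\mathrm{dlog}\,f$ has a pole. If the result is non-zero, scale its largest residue on $C_0$ to $1$. Its reduction on $C_0$ then has opposite residues on each pair. This contradicts the first step for $\mathbf P^1$. ∎

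From now on the glueing points are general.

## 3. Differential symbols

**3.1.** A *datum* over a field $E\supset\mathbf k$ consists of $\beta_0\in K_n(E)$ and of $\beta_i\in K_{n-1}(E)$, indexed by the $\eta_i$. We require that $\beta_0$, and on each component $Z$ the class
$$\beta_Z=\beta_0+\sum\{\eta_i\}\beta_i,$$
satisfy the size condition modulo $p^t$.

In case W this means the following. We are given Witt classes $\varphi_0\in r\langle1\rangle+I^3$ and $\varphi_i\in I^2$, lifting $\beta_0$ and $\beta_i$. Both $\varphi_0$ and $\varphi_Z=\varphi_0+\sum\langle1,\eta_i\rangle\varphi_i$ must be represented by forms of dimension $r$.

Over a Gauss field, 2.2 gives
$$p^{1-t}\,\mathrm{dlog}\,\beta_Z\equiv\Theta_0+\sum_\vartheta\vartheta\wedge\Theta_\vartheta\pmod p.\tag{3.1.1}$$
Here the $\Theta$'s are forms on $E$, namely fixed $\mathbf k$-linear combinations of $\mathrm{dlog}\,\beta_0$ and of the $\mathrm{dlog}\,\beta_i$. Modulo $p$ they depend only on the classes $\beta_Z$ modulo $p^t$.

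**3.2.** In case W we also use a variant of a construction of Kato [Ka]. For a unit $u$, put $\delta(u)=u\otimes u^{-1}\in R\otimes_SR$. This extends to $E^*/E^{*2}$, and the elements $1+\delta(u)$ satisfy the Steinberg relation. We get a ring homomorphism $\delta:W(E)\to R\otimes_SR$.

Let $\mathfrak d$ be the ideal of the diagonal. Then $\mathfrak d^j/\mathfrak d^{j+1}=\Omega^j$, and $\delta$ induces dlog on $I^j/I^{j+1}$. If $x$ is a separating coordinate on $Z$, then
$$\delta(\varphi_Z)=\Theta'_0+(x\otimes1+1\otimes x)\sum_\vartheta(\vartheta/dx)\,\Theta'_\vartheta,\tag{3.2.1}$$
with symmetric tensors $\Theta'_0\in r+\mathfrak d^3$ and $\Theta'_\vartheta\in\mathfrak d^2$ which induce $\Theta_0$ and $\Theta_\vartheta$.

On symmetric tensors in $K\otimes_{K^2}K$, define $\mathsf C(s\,y\otimes y)=\sqrt s\otimes y$ for $s\in K^2$. This operator fixes each $\delta(u)$.

We call a datum *full* if the $\Theta$'s are integral and the support of $\bar\Theta_0$ in $\Omega^1_K$ has dimension at least $l$. In case W we also ask that $\bar\Theta'_0$ have rank $r$.

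**Lemma 3.3.** – *Let $E$ be a strictly henselian Gauss field and $\beta\in K_2(E)$. Suppose that the class of $\beta$ modulo $p^t$ has index dividing $p^t$, and that $\Theta=p^{1-t}\mathrm{dlog}\,\beta$ is integral with reduction of rank at least $2t$. Then the corresponding division algebra has degree $p^t$, each of its subfields is generated by $p$-th roots of elements of $E$, and it is a tensor product of $t$ symbol algebras of degree $p$.*

*Proof*: let $E'$ be a maximal subfield, with residue field $K'$. Gauss fields are defectless [B-G-R, 5.3.2]. So $\mathcal O_{E'}$ is free over $\mathcal O_E$, it is a complete intersection $\mathcal O_E[y_1,\dots,y_m]/(F_1,\dots,F_m)$ with $m=\dim\Omega_{K'/K}\le t$, and $\Omega_{\mathcal O_{E'}/\mathcal O_{\mathbf k}}$ is free.

Since $E'$ splits the algebra, $\Theta$ becomes divisible by $p$ over $\mathcal O_{E'}$. The kernel of $K'\otimes\Omega_K\to\Omega_{K'}$ has dimension $m$, so $\bar\Theta$ has rank at most $2m$. Hence $m=t$ and $K'^p\subset K$. We may take $F_i=y_i^p-G_i(y)$, where $G_i$ has degree $<p$ in each variable and has constant reduction.

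Let $\epsilon_i$ be the form obtained by differentiating the coefficients of $G_i$. On $\mathcal O_{E'}$ we have $\epsilon=\mathsf J\,dy$, where $\mathsf J=\partial F/\partial y$. Complete the $\epsilon_i$ to a basis by forms $dx_j$, and write
$$\Theta=\sum\epsilon_i\wedge\phi_i+(\text{terms in }\epsilon\wedge\epsilon\text{ and }dx\wedge dx),$$
with $\phi_i$ in the span of the $dx_j$. By the rank hypothesis the $\bar\phi_i$ are independent. The $dy\wedge dx$ component of $\Theta$ then shows that $\mathsf J\equiv0\pmod p$. So $G_i$ is constant modulo $p$.

The different is generated by $\det\mathsf J$, and it divides $\operatorname{Tr}1=p^t$. Hence $\mathsf J/p$ is invertible.

Let $\pi^{p-1}=p$. The system $\pi^{-p}F(y+\pi u)=0$ reduces to the étale system $u^p+(\mathsf J/p)u=0$. By Hensel's lemma $E'/E$ is Galois, and $\sigma\mapsto\bar u(\sigma)$ embeds its group in $K'^t$. So the group is elementary abelian, which proves the assertion on subfields.

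Now take a non-central $x$ with $x^p\in E$, and an invertible $y$ with $xyx^{-1}=\zeta y$, where $\zeta$ is a primitive $p$-th root of unity. Conjugation by $x$ acts non-trivially on $E(y)$. This field therefore contains a $y'$ with $y'^p\in E$ which does not commute with $x$. The elements $x$ and $y'$ generate a symbol subalgebra, and we conclude by induction on its centralizer. ∎

**Lemma 3.4.** – *For a full datum, the forms $\Theta_{\omega_{\iota,\nu}}/\varpi_\nu$ are integral. Their reductions $B_{\iota,\nu}$ are periodic, and $\mathsf CB_{\iota,p\nu}=B_{\iota,\nu}$ when $\nu$ and $p\nu$ are both holomorphic.*

*Proof*: if $t=1$, then (2.1.1) gives $B_{\iota,\nu}=\sum\tau_\nu(\eta_i)\,\overline{\mathrm{dlog}\,\beta_i}$, and the lemma follows.

In case B we may assume that $E$ is strictly henselian. It suffices to show that the Brauer class $\alpha$ of $\beta_{C_\iota}$ is killed by $p$, for then it has a decomposition with $t=1$.

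Let $\alpha_0$ be the class of $\beta_0$. At a node with local coordinate $z$ we have $\alpha=\alpha_0+(\psi,z)$ for a character $\psi$. This class has index $[E(\psi):E]\cdot\operatorname{ind}(\alpha_{0,E(\psi)})$, which is at most $p^t=\operatorname{ind}\alpha_0$. So $E(\psi)$ is a subfield of the division algebra of $\alpha_0$, and $p\psi=0$ by lemma 3.3. Thus $p\alpha\in\operatorname{Br}(C_E)$.

By lemma 3.3 again, $p\alpha$ vanishes over the strict henselization of the Gauss field $E(C)$. Descend to a strictly henselian discretely valued subfield of $E$, and enlarge the constants so as to kill the residue along the special fibre. By purity, $p\alpha$ extends to the smooth proper model of $C$. The Brauer group of this model is zero [Gr]. ∎

We put $B_{\iota,\nu_0}=\mathsf CB_{\iota,p\nu_0}$. In case W we define the tensors $B'_{\iota,\nu}=\sum\tau_\nu(\eta_i)\overline{\delta(\varphi_i)}$ for all $\nu\neq0$.

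## 4. Frames

**Lemma 4.1.** – *Consider a full datum over a strictly henselian Gauss field. There is a free direct summand $V$ of the $S$-module $R$, and an element $\theta\in H^0(\bar X_0,\omega)\otimes\operatorname{End}_SV$, such that $d-\theta$ has zero $p$-curvature on each component and the following holds.*

*In cases S and B, $V$ is a subring $S[o_1,\dots,o_l]$, the coefficients of $\theta$ are derivations, and $\sum\vartheta\otimes\Theta_\vartheta=i_\theta\Theta_0$.*

*In case W, $V$ has rank $r$, $\Theta_0'\in V\otimes V$, and $\sum\vartheta\otimes\Theta'_\vartheta=(\theta\otimes1)\Theta'_0$.*

*Proof*: let $L$ be the strict henselization of $E(Z)$ and put $S'=S_L[x]$, so that $R_L=R\otimes_SS'$.

In cases S and B, the size condition and lemma 3.3 show that $\Theta_0=e_H(\mathrm{dlog}\,o)$ and that (3.1.1) equals $e_H(\mathrm{dlog}\,y)$, with units $o_i\in R$ and $y_i\in R_L$. The $d\bar o_i$ are independent because the datum is full. Setting $dx=0$ and comparing supports, we see that the $dy_i$ and the $do_i$ have the same span modulo $dx$. Hence the monomials in $y$ form a basis of $V\otimes S'$.

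Let $\partial_x-\theta$ be the connection for which this basis is horizontal. Its $p$-curvature is zero. Contracting (3.1.1) with it gives $\sum(\vartheta/dx)\Theta_\vartheta=i_\theta\Theta_0$.

In case W, write $\varphi_0=\langle o_1,\dots,o_r\rangle$ and $\varphi_Z=\langle y_1,\dots,y_r\rangle$, and let $V$ be the span of the $o_i$. Identifying $x\otimes1$ with $1\otimes x$ in (3.2.1) shows that the $y_i$ form a basis of $V\otimes S'$. Define $\theta$ in the same way. Applying $\partial_x\otimes1$ before making the identification gives $\sum(\vartheta/dx)\Theta'_\vartheta=(\theta\otimes1)\Theta'_0$.

In all cases the right-hand side is a split injective function of $\theta$. Since the $\vartheta$ are independent, $\theta$ has the required form. ∎

Note that $V$ and $\theta$ are determined by the $\Theta$'s (or the $\Theta'$'s). Their reductions are therefore defined over the residue field of any Gauss field.

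**Lemma 4.2.** – *Let $S$ be an $\mathbb F$-algebra, complete for an ideal $\mathfrak a$. Let $V$ be a free $S$-module with a basis indexed by distinct characters $\chi\in H^\vee$. Let $\theta\in H^0(\bar X_0,\omega)\otimes\operatorname{End}V$ be congruent to $\operatorname{diag}(\mathrm{dlog}\,\bar f^\chi)$ modulo $\mathfrak a$, and suppose that $d-\theta$ has zero $p$-curvature. Then $\theta$ is diagonal in a basis congruent to the given one modulo $\mathfrak a$.*

*Proof*: suppose that the off-diagonal part $\epsilon$ of $\theta$ lies in $\mathfrak a^j$. Modulo $\mathfrak a^{j+1}$, Jacobson's formula shows that the off-diagonal part of the $p$-curvature is
$$-\operatorname{ad}\big(\partial_x-\operatorname{diag}(\partial_x\log\bar f^\chi)\big)^{p-1}(\epsilon/dx).$$
Its vanishing means that each $\bar f^{\chi'-\chi}\epsilon_{\chi\chi'}$ is exact. By lemma 2.3, $\epsilon_{\chi\chi'}=c_{\chi\chi'}\,\mathrm{dlog}\,\bar f^{\chi-\chi'}$ with $c_{\chi\chi'}\in\mathfrak a^j/\mathfrak a^{j+1}$. Conjugation by $1+c$ makes $\theta$ diagonal modulo $\mathfrak a^{j+1}$. ∎

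**Definition 4.3.** – *A datum over a Gauss field is framed if its $\Theta$'s are integral and there are $p$-independent elements $a_1,\dots,a_l\in K$ such that (3.1.1) reduces to $e_H(\mathrm{dlog}(a\bar f))$ on every component. In case W we also ask that (3.2.1) reduce to $\sum_{\chi\in\Phi}\delta((a\bar f)^\chi)$; when $r$ is even, we may first multiply all the $\varphi_i$ and $\varphi_0$ by a common scalar.*

A framed datum is full. For $m\in H\otimes K$ we put $A_m=(i_me_H)(\mathrm{dlog}\,a)$. Powers of $m$ are taken coordinatewise in a basis of $H$.

**Proposition 4.4.** – *For a framed datum, there are $m_\iota\in H\otimes K^p(a)$ such that $B_{\iota,p^i\nu_0}=A_{m_\iota^{p^i}}$ for $1\le p^i\le q$. Modulo $H\otimes\mathbb F$, each $m_\iota$ lies in the span of the $\xi_j$.*

*Proof*: pass to the strict henselization. The reduction of $\theta$ is $\operatorname{diag}(\mathrm{dlog}\,\bar f^\chi)$ in the basis $(a^\chi)$. So lemma 4.2 applies, with a nilpotent ideal $\mathfrak a$.

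In cases S and B, write $\Theta_{\omega_{\iota,\nu}}/\varpi_\nu$ in a basis containing the contractions of $\Theta_0$ with the $l$ standard diagonal derivations. Its coefficients $b$ on these satisfy $\varpi_\nu b\in S$, and its other coefficients satisfy $\varpi_\nu b=0$. Since $\varpi_\nu\ne0$ in $\Lambda$, we get $B_{\iota,\nu}\in A_{H\otimes K^p}$ for every holomorphic $\nu$. As $\mathsf C(A_{m^p})=A_m$, the formula follows by descending from $q\nu_0$. The form $A_{m_\iota}$ is closed, so its coefficients lie in $K^p(a)$. In these cases the $\xi_j$ span $H$.

In case W the same argument gives $B'_{\iota,p^i\nu_0}=\sum_\chi(m_\chi^{p^i}\otimes1)\delta(a^\chi)$. These tensors lie in $\mathfrak d^2$. By (1.4.1), $m_\chi=\chi(m)+m_*$ for some $m\in H\otimes K$ and $m_*\in K$, with $m_*=0$ if $r$ is odd. Passing to $\mathfrak d^2/\mathfrak d^3$ gives the formula.

It remains to show that $c(m)\in\mathbb F$ when $r\ne14$. The symmetry of $B'_{\iota,\nu_0}$ means that
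$$m_\chi=\sum_{\chi'\in\Phi}u_{\chi\chi'},\qquad u_{\chi\chi'}=u_{\chi'\chi}\in K^2a^{\chi+\chi'}.$$
Now $c(m)=m_{b_i}+m_{b_i+c}$ for every $i$. By (1.4.2) it involves only the characters $0$ and $c$, and the component along $c$ cancels by symmetry. So $c(m)$ is a square.

The tensor $\mathsf CB'_{\iota,\nu_0}=B'_{\iota,\nu_0/2}$ is again symmetric and of the same shape, with $c(m)$ replaced by its square root. By iteration, $c(m)\in\bigcap K^{2^i}=\mathbb F$. ∎

**Proposition 4.5.** – *Suppose that $K=\kappa(T)$ and that the $\Theta$'s are integral. Suppose that the $\bar\Theta$'s (and $\bar\Theta'$'s) are regular at $T=0$, and that their restrictions to this point are those of a frame over $\kappa$. Then the datum is framed, by units at $T=0$ which lift this frame.*

*Proof*: the datum is full, so lemma 4.1 gives by reduction a subspace $\bar V\subset K$ and an element $\bar\theta$. By lemma 3.4, $\bar\theta=\sum\mathrm{dlog}\,\bar f_\gamma\otimes\theta_\gamma$.

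Let $\mathcal O$ be the local ring at $T=0$. The dimension of the support of $\bar\Theta_0$ (resp. the rank of $\bar\Theta'_0$) does not drop on restriction to this point. Hence $\bar V\cap\mathcal O$ is a free $\mathcal O^p$-module whose fibre maps isomorphically onto the span of the given monomials $a^\chi\in\kappa$. This module is stable under the $\theta_\gamma$.

By lemma 4.2, $\bar\theta$ is diagonal over the completion of $\mathcal O^p$. The residues of its diagonal entries lie in $\mathbf F_p$, since the $p$-curvature is zero, so they are the same as at $T=0$. Consequently the $\theta_\gamma$ commute and have eigenvalues in $\mathbf F_p$. We get a basis $(a_\chi)$ of $\bar V\cap\mathcal O$ in which $\bar\theta=\operatorname{diag}(\mathrm{dlog}\,\bar f^\chi)$.

In cases S and B, let $a_1,\dots,a_l$ be the eigenvectors for the standard basis of $H^\vee$. The form $\bar\Theta_0$ and its contractions with the $\theta_\gamma$ are closed. So its coefficients on the products of the $\mathrm{dlog}\,a_i$ lie in $K^p$. As $\bar\Theta_0$ is logarithmic, they lie in $\mathbf F_p$. Therefore $\bar\Theta_0=e_H(\mathrm{dlog}\,a)$, and the datum is framed.

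In case W, the symmetry of the tensors $(\theta_\gamma\otimes1)\bar\Theta'_0$ gives $\bar\Theta'_0=\sum s_\chi a_\chi\otimes a_\chi$. The relation $\mathsf C\bar\Theta'_0=\bar\Theta'_0$ gives $s_\chi=a_\chi^{-2}$. Since $\bar\Theta'_0-r$ and the $\bar\Theta'_\vartheta$ lie in $\mathfrak d^2$, the family $(a_\chi)$ belongs to $(\mathcal C+\langle\mathbf 1\rangle)^\perp\otimes K^*/K^{*2}$. We conclude by (1.4.1). ∎

## 5. An example

**5.1.** Let $g$ be larger than the arithmetic genus of $X_0$. Attach a smooth tail at a point of $C_0$, so as to get a stable curve of genus $g$ over $\mathbf k$. Choose a smoothing $\mathcal X$ over $\mathbf k[[\varepsilon]]$ whose generic fibre has $3g-3$ algebraically independent moduli over $\mathbf Q$.

Let $X$ be this generic fibre over the field $\mathbf k_1$ of Puiseux series. Specialization to the components maps $H^1(X,\mu_{p^t})$ onto $\mathcal H$.

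Let $F_0$ be the strict henselization of the Gauss field $\mathbf k(a_1,\dots,a_l,(w_\iota)_{\iota\in\mathcal I})$, and $\kappa$ its residue field. Note that $\kappa$ does not depend on $q$. Let $F$ be the field of Puiseux series over $F_0$.

**Proposition 5.2.** – *There is a topologically trivial $G$-bundle on $X_F$ whose invariants specialize to a datum over $F_0$ which is framed by $\bar a$, and such that for $\iota=(j,\chi,\pm)$*
$$m_\iota=(u_\iota^p+\lambda_\iota\bar w_\iota^p\bar a^\chi)\,\xi_j,\qquad u_\iota\in\kappa,\ \lambda_\iota\in\mathbb F^*.\tag{5.2.1}$$

*Proof*: fix $\iota$ and put $u=w_\iota^pa^\chi$. Let $E_0$ and $E_1\subset F_0$ be the henselization and the strict henselization of $\mathbf k(u)$. Let $Y$ be $C_\iota$ with its self-glueings.

*A function on $Y$.* Let $P$ be a point with general reduction. By lemma 2.3, $\bar f^\chi\vartheta$ is not exact for $0\ne\vartheta\in H^0(\bar Y,\omega)$. Hence the linear forms $\vartheta\mapsto\operatorname{res}_P(g^pf^\chi\vartheta)$, where $g$ is an integral Laurent polynomial in a local coordinate, exhaust the dual of $H^0(\bar Y,\omega)\otimes\Lambda$. Choose $\phi=g^pf^\chi$ which gives the coordinate along $\omega_{-\nu_0}$.

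Put $U=(\zeta-1)^pu/\varpi_{-\nu_0}$, and let $D$ be the part of $\operatorname{div}(1-U\phi)$ in the residue disc of $P$. It has degree $0$. Its multiplicity at $P$ is divisible by $p$, and $uf^\chi$ is a $p$-th power at its other points.

If $\eta$ is a unit on the disc, Weierstrass preparation expresses $\eta(D)$ as an integral power series
$$\eta(D)=1+U\operatorname{res}_P(\phi\,\mathrm{dlog}\,\eta)+O(U^2).$$
By 2.1, both $v(pU)$ and $2v(U)$ exceed $p/(p-1)$. Up to terms of higher valuation, $\eta(D)$ is therefore $1+(\zeta-1)^p\tau_{-\nu_0}(\eta)u$ for $\eta\in H^1(C,\mu_p)$, and it is $1$ for the $f_\gamma$ of the self-glued pairs.

These values compute the Kummer class of $D$ in the generalized jacobian of $Y$, which is thus unramified over $E_0$. Its image in the cohomology of $\mathbb F(u)$ with coefficients in $H^1(C,\mu_p)$ is the class of a system
$$Y_i-Y_i^p=\epsilon_iu,\qquad\epsilon_i\in\mathbb F.$$
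The vector $\sum\epsilon_i\eta_i$ is, up to a non-zero scalar, dual to $\tau_{-\nu_0}$ for the Weil pairing. So $\sum\tau_{\nu_0}(\eta_i)\epsilon_i\ne0$.

Over $E_1$ there is therefore a function $h$ on $Y$, invertible at all the glueing points, with $\operatorname{div}h\equiv D\pmod p$. Among the pairs glued to $C_0$, only one is a ramification locus of $f^\chi$. Normalize $h$ to be $1$ at one of its two points.

Consider the class $\alpha=\{h,uf^\chi\}$. It is unramified away from the glueing points, it has opposite residues on each self-glued pair, and it is locally trivial at the point just chosen. By reciprocity it is unramified at the other points glued to $C_0$. Hence $\alpha=\sum\{\eta_i,g_i\}$, with $g_i\in E_1^*$ and with $\eta_i$ running over a basis of $H^1(C,\mu_p)$ and the $f_\gamma$ of the self-glued pairs.

In particular $\alpha$ is locally trivial at every point glued to $C_0$. After multiplying $h$ by a norm from the Kummer extension defined by $uf^\chi$, we may assume that $h=1$ at these points. Extend $h$ by $1$ to the other components, and call the result $h_\iota$.

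*The bundle.* Lift the zeros and poles of $h_\iota$ to étale multisections of $\mathcal X_{F_0[[\varepsilon]]}$. The kernel of specialization on Picard groups is divisible, so the $\mu_p$-torsor $h_\iota$ lifts to their complement. Lift $af$ to an $\hat H$-torsor on $X_F$, and multiply it by the images of these $\mu_p$-torsors under the cocharacters $\lambda$ of 1.1 (b).

At a point where $h_\iota$ ramifies, $(af)^\chi$ is locally a $p$-th power, because $\alpha$ is unramified there. The local torsor thus comes from $\ker\chi\times\mu_p$, and its first factor is unramified. The second factor dies in $\ker\chi\times\mathbf G_m$, which maps to $G'$. So the induced $G'$-torsor extends to a bundle on $X_F$.

In case B we adjust its degree to $0$. To do so, twist by an $\hat H$-local system on the tail whose holonomies have a suitable commutator in $\pi_1(G')$. This changes nothing on $X_0$.

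On $C_\iota$ the invariant is $p^{t-1}$ times
$$e_H(af)+\{h_\iota\}\,(i_{\xi_j}e_H)(af).$$
By Tsen's theorem, the second term is $\alpha\cdot\{a^{\chi'}\}$ if $i_{\xi_j}e_H=\chi\wedge\chi'$. If $n=2$, it is a non-zero multiple of $\alpha$. The original function $h$ reduces to a $p$-th power, since $\bar C$ has $p$-rank $0$. So the datum is framed by $\bar a$. Moreover $m_\iota$ is a non-zero constant multiple of $m\xi_j$, where
$$m\,\mathrm{dlog}\,u=\sum\tau_{\nu_0}(\eta_i)\,\mathrm{dlog}\,\bar g_i.$$

*Computation of $m$.* An element $\sigma\in\operatorname{Gal}(E_1/E_0)$ changes $\alpha$ by $\{\eta_\sigma,u\}$, where $\eta_\sigma$ is the Kummer cocycle. So it changes $m$ by $\tau_{\nu_0}(\eta_\sigma)$. With the appropriate sign for the $\epsilon_i$, the difference
$$m'=m-\sum\tau_{\nu_0}(\eta_i)Y_i$$
therefore lies in $\mathbb F(u)$.

The $Y_i$ generate an étale cover of the affine line. By proposition 4.4 the form $m^q\mathrm{dlog}\,u$ is periodic, so $m'$ has no pole on $\mathbf G_m$. The forms $Y_i\,\mathrm{dlog}\,u$ are fixed by $\mathsf C$, so $m'\mathrm{dlog}\,u$ is periodic as well. Hence $m'$ is constant. Since $Y_i=Y_i^p+\epsilon_iu$, we obtain (5.2.1). ∎

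## 6. Rigidity along rational curves

We write $A_j=A_{\xi_j}$, and denote by $A_j^0$ and $m^0_\iota$ the forms and vectors of proposition 5.2.

**Lemma 6.1.** – *The following holds if $q$ is large enough in terms of $G$. Consider a datum with residue field $K=\kappa(T)$, framed by units at $T=0$ whose values are $p$-independent. Suppose that the $A_j$ and $m_\iota$ are regular at $T=0$, with values $A^0_j$ and $m^0_\iota$. Then $A_j=A_j^0$ and $m_\iota=m_\iota^0$.*

*Proof*: by proposition 4.4, $m_\iota=\sum m_{\iota,j}\xi_j$. Let $h$ be the degree of the common polar divisor of the $m_{\iota,j}$ on $\mathbf P^1_\kappa$. Let $\Sigma$ be the degree of the set of poles of the $A_j$.

*The functions have few poles.* The sheaf of absolute differentials of $\mathbf P^1_\kappa$ is $(\Omega_\kappa\otimes\mathcal O)\oplus\mathcal O(-2)$. So the non-zero section $\bigwedge_jA_j$ of $\bigwedge^{|J|}(\Omega^{n-1})$ has zeros of total degree at most $|J|\Sigma$.

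The forms $A_j$ and $\sum_jm_{\iota,j}^qA_j$ are periodic. Hence $m_{\iota,j}^q\bigwedge A_j$ has poles of order at most $|J|$. For $q>|J|$ this gives
$$qh\le|J|(|J|+1)\,\Sigma.\tag{6.1.1}$$

*The functions determine the forms.* Let $K'=K^p(a)$. At $T=0$ this field has uniformizer $T^p$, and its residue field $\kappa'$ is generated over $\kappa^p$ by the frame $\bar a$ of the example. By (5.2.1), $K'$ is generated over $K^p$ by the $m_{\iota,j}$. Call a form *basic* if it is built from elements of $K'$ and their differentials.

Let $\mathcal K$ be the set of families $(A'_j)$ of basic $(n-1)$-forms such that each $A'_j$ and each $\sum_jm_{\iota,j}A'_j$ is closed, with basic image under $\mathsf C$. It is a vector space over $K'^p$, and it contains $(A_j)$.

Let $T^{pi}(A''_j)$ be the leading term at $T=0$ of a non-zero element of $\mathcal K$. Closedness and (5.2.1) give $A''_j=\phi A^0_j$, where $\phi=\sum_{\chi\in\Pi_j}\phi_\chi^p\bar a^{-\chi}$ with $\phi_\chi\in\kappa$. In the images under $\mathsf C$, the coefficients of $T^iA^0_j$ are
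$$\phi_0\qquad\text{and}\qquad u_\iota\phi_0+\lambda_\iota^{1/p}\bar w_\iota\phi_\chi\quad\text{for }\iota=(j,\chi,\pm).$$

If $p\nmid i$, these coefficients must all vanish, which is absurd. So $p\mid i$, and they lie in $\kappa'$. We also have $u_\iota\in\kappa'$, since $\mathsf C(A_{m^0_\iota})=u_\iota A^0_j$ is closed. Thus $\bar w_\iota\phi_\chi\in\kappa'$ for both signs. The ratio of the two elements $\bar w_\iota$ is not in $\kappa'$, so $\phi_\chi=0$ for $\chi\ne0$. Hence $A''_j\in\kappa'^pA^0_j$.

It follows that a basis of the lattice of elements of $\mathcal K$ regular at $0$ has linearly independent values over $\kappa$. Therefore *every $K'^p$-basis of $\mathcal K$ is linearly independent over $K$*, and $\dim\mathcal K\le|J|$.

*Conclusion.* Below, $c_1$ and $c_2$ depend only on $p$, $J$, $\mathcal I$ and $[\kappa:\kappa^p]$, and not on $q$.

The conditions defining $\mathcal K$ can be written with the $m_{\iota,j}$ alone, by a bounded number of products, differentiations and applications of $\mathsf C$. They are linear over $K^{p^2}$. Write them in the basis of monomials in $T$ and in a $p$-basis of $\kappa$. By Cramer's rule, $\mathcal K$ is spanned by families whose coefficients have degree at most $c_1(h+1)$ in $T$.

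Extract from these a $K'^p$-basis $(A^{(i)})$. Outside a set of degree at most $c_2(h+1)$, its members are regular and independent in every fibre. We have $(A_j)=\sum\psi_i^pA^{(i)}$ with $\psi_i\in K'$. Outside this set the order of $(A_j)$ is thus a multiple of $p$, and so it is not $-1$. As the $A_j$ have only simple poles, we get $\Sigma\le c_2(h+1)$.

Together with (6.1.1), this forces $h=0$ when $q$ is large. So $m_\iota=m^0_\iota$. The space $\mathcal K$ is then $\bigoplus K'^pA^0_j$, and $A_j=\psi_j^pA^0_j$. This form has at most simple poles, so $\psi_j$ is constant, equal to $1$. ∎

For $\rho\in\mathbf Q$, give $F_0(T)$ the Gauss valuation with $v(T)=\rho$. After rescaling $T$, its residue field is $\kappa(T)$. We call a datum over $F_0(T)$ *standard at $\rho$* if it is framed by elements of $\kappa$, with $A_j=A^0_j$ and $m_\iota=m_\iota^0$.

**Proposition 6.2.** – *A datum over $F_0(T)$ which is standard for $\rho\gg0$ is standard for $\rho\ll0$.*

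*Proof*: write the $\Theta$'s and the $\Theta_{\omega_{\iota,\nu}}/\varpi_\nu$ in terms of $da_i$, $dw_\iota$ and $\mathrm{dlog}\,T$. We obtain finitely many rational functions of $T$. In case W, add to them the diagonal entries of $\varphi_0$ and of the $\varphi_i$.

Cut $\mathbf Q$ at finitely many points so that, on each open interval, each of these functions has one dominant monomial, and its valuation is either always positive, always zero or always negative.

Suppose that the datum is standard just above a cut point $\rho$. By continuity our forms are integral at $\rho$. Their reductions are regular at $T=0$, with the values that they take on the interval.

The same holds for the tensors, after multiplying by a monomial if $r$ is even. Indeed, if $g(0)=1$, then $\delta(g)-1$ and $\delta(T)(\delta(g)-1)$ are regular at $0$ and restrict to zero there.

By proposition 4.5 the datum is framed at $\rho$, say by $a$. By lemma 6.1, $A_j=A^0_j$ and $m_\iota=m^0_\iota$.

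For $\chi\in\Pi_j$, the form $\mathrm{dlog}\,a^\chi$ lies in the support of $A^0_j$. It has no $dT$ component, so it has no pole at $T=\infty$. The values of these forms at $\infty$ span the supports of the $A_j^0$, whose sum has dimension $l$. Up to $p$-th powers, $a$ therefore specializes at $\infty$ to a frame over $\kappa$.

All our reduced forms have at most logarithmic poles at $\infty$, so the forms remain integral just below $\rho$. Their reductions there, and those of the tensors, are given by the values at $\infty$. So the datum is standard on the next interval. ∎

## 7. Application to the moduli of $G$-bundles

**Theorem 7.1.** – *Let $G$ be a simple complex group which is not a half-spin quotient of $\mathbf{Spin}_{8j+4}$, $j\ge1$. There is an integer $g_0$ such that, for a very general curve $X$ of genus $g\ge g_0$:*

*(i) the stack $\mathcal M_G$ is stably rational if $G$ is $\mathbf{SL}_r$ or $\mathbf{Sp}_{2r}$, and it is not retract rational otherwise;*

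*(ii) if $G$ is exceptional or not simply connected, the variety $M_G$ is not retract rational.*

*Proof*: the positive assertion is classical, and holds for every curve (compare [Ho]). Let $L$ be a line bundle of large degree.

For $\mathbf{SL}_r$, any $r-1$ general sections of $\mathcal E\otimes L$ exhibit it as an extension of $L^r$ by $\mathcal O^{r-1}$. So the vector bundle with fibre $H^0(\mathcal E\otimes L)^{r-1}$ is birational to a vector space.

For $\mathbf{Sp}_{2r}$, a general section gives a subbundle $L^{-1}\subset\mathcal E$, and hence a symplectic bundle $\mathcal E'$ of rank $2r-2$. The pair is recovered from a class in $H^1(\mathcal E'\otimes L^{-1})$ and a point of an affine space under $H^1(L^{-2})$. We conclude by induction on $r$.

We turn to the negative assertions. Fix $q$ as in lemma 6.1, and let $g_0$ exceed the genus of $X_0$. Any complex curve with algebraically independent moduli is carried to the curve $X$ of 5.1 by an isomorphism $\mathbf C\simeq\mathbf k_1$. So it suffices to treat this curve.

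Let $M$ be either $M_G$, or a variety birational to a vector bundle over an open substack of $\mathcal M_G$. The invariant $e$ of the generic bundle is defined over $\mathbf k_1(M)(X)$. In case (ii), this holds because $e$ depends only on the adjoint torsor, which descends since a general bundle has only central automorphisms [Fal].

This invariant is unramified on $X_{\mathbf k_1(M)}$, so it comes from the étale cohomology of this curve. By the Künneth formula it can be written
$$\beta_0+\sum\{\eta_i\}\beta_i .$$
Here the $\eta_i$ are a basis of $H^1(X,\mu_{p^t})$, the $\beta$'s are defined over $\mathbf k_1(M)$, and $\beta_0$ is the value at a $\mathbf k_1$-point of $X$. In case W, induction on the powers of $I$ gives in the same way $\varphi=\varphi_0+\sum\langle1,\eta_i\rangle\varphi_i$. Fix finitely many functions on $M$ which express all these classes.

Consider the bundle of proposition 5.2 and the trivial bundle. Since $\mathcal M_G$ is smooth and irreducible, each of them deforms over $F[[\varepsilon']]$ to a generic bundle. Over the field $F'$ of Puiseux series in $\varepsilon'$, we get two points of $M$ lying over its generic point.

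Suppose that $M$ is retract rational. Then these two points are the values at $0$ and $\infty$ of a rational map $\mathbf P^1_{F'}\dashrightarrow M$. Our functions pull back to elements of $F'(T)$ which are invertible at $0$ and $\infty$.

The field $F'$ has a valuation with residue field $F_0$ and value group $\mathbf Q^2$. Each choice of $v(T)\in\mathbf Q^2$ gives a Gauss valuation on $F'(T)$ with residue field $F_0(T)$. The size conditions are preserved by specialization, so we obtain a datum over $F_0(T)$ for each choice.

Using the Newton polygons of our functions, we get a finite chain of such data with three properties:

- the first datum is constant, and defines the same classes as the example;
- the last datum is constant, and defines the same classes as the trivial bundle;
- the leading monomials at $\infty$ of the functions of each datum are the leading monomials at $0$ of those of the next.

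For $\rho\gg0$ (resp. $\rho\ll0$), replacing the functions by their leading monomials at $0$ (resp. $\infty$) changes neither the $\Theta$'s nor the $\Theta'$'s modulo $p$. The first datum is standard. By proposition 6.2, so is the last. But the last datum has $\bar\Theta_0=0$, which is a contradiction. ∎

**Remark 7.2.** – By taking products, we get the following. For a simply connected semi-simple group $G$ and a very general curve of large genus, $\mathcal M_G$ is stably rational if and only if $G$ is special.

**Remark 7.3.** – The proof does not cover the excluded half-spin groups, nor the coarse spaces of the simply connected classical groups. I have not tried to estimate $g_0$.
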